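\documentclass[oneside,english,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{amssymb}
\usepackage{mathtools}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\sfp}{\mathsf{p}}
\newcommand{\sfq}{\mathsf{q}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
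\newcommand{\cT}{\mathcal{T}}
\newcommand{\tp}{\intercal}
\newcommand{\dd}{\mathop{}\!\mathrm{d}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Var}{Var}
\allowdisplaybreaks

\title[A formula and a rate for vector-spin free energies]{A variational formula and the rate of convergence for the free energy of non-convex vector spin glasses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that the enriched free energy of a vector spin glass with $N$ sites
is within $N^{-1/2}$, up to a logarithmic factor, of an explicit variational
formula. The interaction need not be convex, and the spin distribution is any
compactly supported measure. The exponent $1/2$ is optimal. We also show that
the limit is not always the viscosity solution of the associated
Hamilton--Jacobi equation, which disproves a conjecture of Mourrat. The main
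new tool is that, under a transitive symmetry, the expected logarithm of a
Gaussian partition function is concave in the covariance.
\end{abstract}
\maketitle

\section{Introduction}
\label{sec:intro}

Ho \cite{Ho} proved that the free energy of a vector spin glass converges
whether or not the interaction is convex. We give a variational formula for
the limit, find the worst-case exponent of the rate of convergence, and show
that the Hamilton--Jacobi conjecture for the limit is false in general.

Let $D\geq1$, let $P_1$ be a probability measure on the closed unit ball of
$\R^D$, and put $P_N=P_1^{\otimes N}$. Any compactly supported measure is
brought to this form by rescaling the spins. Let $\xi:\R^{D\times D}\to\R$
be given by an everywhere absolutely convergent power series, with
$\xi(0)=0$. For each $N\geq1$, let $H_N$ be a centered Gaussian process on
$\R^{D\times N}$ such that
\[
 \E[H_N(\sigma)H_N(\tau)]=N\xi(R(\sigma,\tau)),
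 \qquad R(\sigma,\tau)=N^{-1}\sigma\tau^\tp.
\]
For matrices we write $a\cdot b=\tr(ab^\tp)$ and $|a|^2=a\cdot a$. The cone
of positive semidefinite $D\times D$ matrices is $S^D_+$, and $\preceq$ is
its order. The set of right-continuous increasing paths $[0,1)\to S^D_+$ is
$\cQ$, and
\[
 \cQ_r=\cQ\cap L^r,\qquad
 \cK=\{\sfp\in\cQ:\tr\sfp\leq1\},\qquad
 \langle\sfp,\sfq\rangle=\int_0^1\sfp(s)\cdot\sfq(s)\dd s.
\]
Bounded paths are extended to $s=1$ by continuity.

Let $\mathfrak R$ be the Ruelle probability cascade whose overlap
$\alpha\wedge\alpha'$ is uniform on $[0,1]$; see
\cite[Section~4]{CM}. Given $\mathfrak R$ and $\sfq\in\cQ_\infty$, let
$W_N^{\sfq}(\alpha)$ be a centered Gaussian field, independent of $H_N$,
with $N$ independent columns of covariance $\sfq(\alpha\wedge\alpha')$. For
$t\geq0$, the enriched free energy with a finite reference measure $\mu\ne0$
is
\begin{align*}
 H_N^{t,\sfq}(\sigma,\alpha)
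 &=\sqrt{2t}\,H_N(\sigma)-tN\xi(R(\sigma,\sigma))
   +\sqrt2\,W_N^{\sfq}(\alpha)\cdot\sigma-\sfq(1)\cdot\sigma\sigma^\tp,\\
 \bar F_N(t,\sfq;\mu)
 &=-\frac1N\E\log\iint\exp\bigl(H_N^{t,\sfq}(\sigma,\alpha)\bigr)
   \dd\mu(\sigma)\dd\mathfrak R(\alpha).
\end{align*}
We write $\bar F_N(t,\sfq)$ if $\mu=P_N$, and $\bar F_N(t,\sfq;\Sigma)$ if
$\mu=\mathbf1_\Sigma P_N$. These functions are $1$-Lipschitz in $\sfq$ for
the $L^1$ norm, so they extend to $\cQ_1$.

Our formula involves only one-site quantities. Let $\mathcal P$ be the set of
probability measures of finite relative entropy with respect to $P_1$. For
$\nu\in\mathcal P$, set
\[
 \psi^\nu(\sfq)=\sup_h\Bigl\{\bar F_1(0,\sfq;e^hP_1)+\int h\dd\nu\Bigr\},
\]
where $h$ ranges over bounded Borel functions. Thus $\psi^\nu(0)$ is the
relative entropy of $\nu$. Define
\begin{equation}
 f(t,\sfq)=\inf_{\nu\in\mathcal P}\ \sup_{\sfp\in\cK}\ \inf_{\sfq'\in\cQ_\infty}
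 \Bigl\{\psi^\nu(\sfq')+\langle\sfp,\sfq-\sfq'\rangle
 +t\int_0^1\xi(\sfp(s))\dd s\Bigr\}.
 \label{eq:formula}
\end{equation}

\begin{thm}
\label{thm:main}
Each $\psi^\nu$ is convex, and $\bar F_N(t,\sfq)\to f(t,\sfq)$ for all
$t\geq0$ and $\sfq\in\cQ_1$. Moreover, for all $T,Q<\infty$ there is a
constant $C=C_{D,\xi,T,Q}$, independent of $P_1$, such that for all $N\geq2$,
\begin{equation}
 \sup_{0\leq t\leq T,\ |\sfq|_{L^\infty}\leq Q}
 |\bar F_N(t,\sfq)-f(t,\sfq)|\leq C\,\frac{(\log N)^{1+D/2}}{\sqrt N}.
 \label{eq:rate}
\end{equation}
\end{thm}

Mourrat \cite{M21,M23} conjectured that $\bar F_N$ converges to the viscosity
solution $u$ of
\begin{equation}
 \partial_tu-\int_0^1\xi(\partial_{\sfq}u)=0\quad\text{on }\R_+\times\cQ_2,
 \qquad u(0,\cdot)=\bar F_1(0,\cdot).
 \label{eq:hj}
\end{equation}
The case $\sfq=0$ is stated as an open problem in
\cite[Conjecture~1.2]{CHI}. A single model shows that this case fails and
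that the exponent in \eqref{eq:rate} cannot be improved.

\begin{thm}
\label{thm:example}
Let $D=3$, let $P_1$ be uniform on the four points $(e_i\pm e_3)/\sqrt2$,
$i\in\{1,2\}$, and let
\[
 \xi(a)=x^4+y^4+5xy(x^2+y^2)+32x^3y^3z,
 \qquad(x,y,z)=2(a_{11},a_{22},a_{33}).
\]
There is $c>0$ such that, for every sufficiently large $t$,
\begin{enumerate}
\item[(i)] $f(t,0)\geq u(t,0)+c$;
\item[(ii)] $\sup_{|\sfq|_{L^\infty}\leq4}|\bar F_N(t,\sfq)-f(t,\sfq)|
\geq cN^{-1/2}$ for every $N\geq1$.
\end{enumerate}
\end{thm}

Theorem~\ref{thm:main} rests on the following finite-dimensional inequality.

\begin{thm}
\label{thm:concavity}
Let a group $G$ act transitively on a finite set $I$. Let $Y$ be a random
vector in $\R^I$ with a log-concave and $G$-invariant law, for instance
$Y=0$. Let $X_c$ be a centered Gaussian vector with covariance $c$,
independent of $Y$. Then
\[
 c\longmapsto\E\log\sum_{i\in I}\exp\bigl(X_c(i)+Y(i)\bigr)
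\]
is concave on the cone of $G$-invariant positive semidefinite matrices.
\end{thm}

\subsection{Related work}

Chen and Mourrat \cite{CM} represented the limit, when it exists, as a
critical value. Ho \cite{Ho} proved that it exists, with the rate $N^{-1/4}$
for finitely supported $P_1$ and a constant depending on $P_1$. Chen, Ho and
Issa \cite{CHI} then expressed the limit as a minimum over $\nu$ of a
relative entropy plus the viscosity solution of an infinite-dimensional
Hamilton--Jacobi equation. The functions $\psi^\nu$ correspond to their
initial conditions. Because these functions are convex, we obtain a Hopf
formula in place of the viscosity solution. Such convexity, and the resulting
formula, were known for multi-species Ising spins that are centered
\cite{CIM,HoConcavity} or have a fixed magnetization \cite{BM}, and for
spherical spins \cite{CMspherical,Chen}. The conjecture on \eqref{eq:hj} is
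known to hold for convex $\xi$ \cite{CM} and in the settings of
\cite{CIM,CMspherical,CMperceptron}.

Several of our tools come from these works. The decomposition according to
the empirical measure is from \cite{Ho,CHI,BM}. Lemma~\ref{lem:variance} is
the Brascamp--Lieb argument of Aronow and Lopatto \cite{AL}, in the form given
in \cite{Ho}. It was introduced to obtain a rate for the
Sherrington--Kirkpatrick model. Our interpolation adapts to the system, in
the spirit of \cite{BarbierMacris}. The proof of
Theorem~\ref{thm:concavity} uses the $L^2$ method as in \cite{CFM}, and was
suggested by an analogy with the stability of flat Gaussian partitions proved
by Milman and Xu \cite{MX}.

We do not know whether the logarithm in \eqref{eq:rate} can be removed.
Theorem~\ref{thm:example} does not decide the conjecture for the bipartite
interaction $\xi(a)=a_{11}a_{22}$.

\subsection*{Organization}

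Section~\ref{sec:reduction} reduces Theorem~\ref{thm:main} to a finite-size
Hopf formula for configurations with a given empirical measure.
Section~\ref{sec:convexity} proves Theorem~\ref{thm:concavity} and transfers
it to the cascade. In Section~\ref{sec:interpolation}, convex duality
provides an interpolation that lowers the degree of the interaction one step
at a time. Its error is bounded in Section~\ref{sec:decoupling}.
Section~\ref{sec:example} proves Theorem~\ref{thm:example}.

\section{Reduction to a fixed empirical measure}
\label{sec:reduction}

Until Section~\ref{sec:example}, we take $N\geq2$, $t\leq T$ and
$|\sfq|_{L^\infty}\leq Q$ in all estimates, and $C$ depends only on
$D,\xi,T,Q$. All spins lie in the unit ball. For $g:\cQ_\infty\to\R$, put
\[
 g^*(\sfp)=\sup_{\sfq'\in\cQ_\infty}\{\langle\sfp,\sfq'\rangle-g(\sfq')\},
 \qquad
 \cS_tg(\sfq)=\sup_{\sfp\in\cK}
 \Bigl\{\langle\sfp,\sfq\rangle+t\int_0^1\xi(\sfp)-g^*(\sfp)\Bigr\},
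\]
so that $f(t,\cdot)=\inf_\nu\cS_t\psi^\nu$. A path $\sfp$ is a subgradient of
$g$ at $\sfq$ if $g(\sfq)=\langle\sfp,\sfq\rangle-g^*(\sfp)$. We call $g$
\emph{admissible} if it has a subgradient in $\cK$ at every point. Admissible
functions are convex. By Helly's theorem $\cK$ is compact in $L^1$, so a
finite pointwise limit of admissible functions is admissible.

\begin{prop}
\label{prop:orbit}
Let $\Sigma\subset\R^{D\times N}$ be the orbit of one configuration under
permutations of the sites, and let $\mu$ be a positive multiple of the
counting measure on $\Sigma$. Then $g=\bar F_N(0,\cdot\,;\mu)$ is admissible,
and
\[
 |\bar F_N(t,\sfq;\mu)-\cS_tg(\sfq)|\leq C(\log N)^{3/2}N^{-1/2}.
\]
\end{prop}

We assume this proposition for the rest of the section.

\subsection{Preliminaries}
\label{sec:prelim}

Let $\sC_d$ be the $D^d\times D^d$ matrix with entries
$\frac1{d!}\partial_{a_{i_1j_1}}\cdots\partial_{a_{i_dj_d}}\xi(0)$. It is a
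positive multiple of the covariance matrix of the variables
$\partial_{\sigma_{i_1,1}}\cdots\partial_{\sigma_{i_d,d}}H_d(0)$. Hence
\begin{equation}
 \xi(a)=\sum_{d\geq1}\sC_d\cdot a^{\otimes d},\qquad\sC_d\succeq0,\qquad
 \sum_{d\geq1}r^d|\sC_d|<\infty\quad\text{for all }r>0.
 \label{eq:tensor}
\end{equation}
A map of the form $y\mapsto\sum_jb_jyb_j^\tp$ is called completely positive.
For $\sB\succeq0$ acting on a tensor product, the identity
\[
 \sB\cdot(x\otimes y)=x\cdot\cT_{\sB}(y)=\cT_{\sB}^*(x)\cdot y
\]
defines two completely positive maps, as one sees by diagonalizing $\sB$.
Therefore, on positive semidefinite matrices, the gradient of
$\sB\cdot(a_1\otimes\cdots\otimes a_r)$ with respect to one factor is
positive semidefinite and increasing in the other factors. In particular
$\nabla\xi(\sfp)\in\cQ_\infty$ for $\sfp\in\cK$.

Let $c$ be a bounded right-continuous increasing path of covariance kernels
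on $\supp\mu$. Given $\mathfrak R$, let $w^c(\sigma,\alpha)$ be centered
Gaussian with covariance $c(\alpha\wedge\alpha')_{\sigma\sigma'}$, and set
\[
 \cF(c)=-\E\log\iint\exp\bigl(\sqrt2\,w^c(\sigma,\alpha)-c(1)_{\sigma\sigma}\bigr)
 \dd\mu(\sigma)\dd\mathfrak R(\alpha).
\]
The choice $c=N(t\xi(R)+\sfq\cdot R)$ gives $N\bar F_N(t,\sfq;\mu)$. By
Gaussian integration by parts, the derivative of $\cF$ in a direction
$\kappa$ is $\E\langle\kappa(\alpha^1\wedge\alpha^2)_{\sigma^1\sigma^2}\rangle$.
Here $\langle\cdot\rangle$ is the Gibbs average, and $\alpha^1\wedge\alpha^2$
is uniform under $\E\langle\cdot\rangle$ \cite[Proposition~4.8]{CM}. Thus
\begin{equation}
 |\cF(c)-\cF(c')|\leq\int_0^1\sup_{\sigma,\tau}
 |c(s)_{\sigma\tau}-c'(s)_{\sigma\tau}|\dd s.
 \label{eq:comparison}
\end{equation}
Suppose that $c=c_l$ on $[\zeta_l,\zeta_{l+1})$, where
$0=\zeta_0<\cdots<\zeta_{r+1}=1$. Let $z_0,\ldots,z_r$ be independent
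centered Gaussian fields with covariances $2(c_l-c_{l-1})$, where $c_{-1}=0$.
Then $\cF(c)=-\E X_0$, with
\begin{equation}
 X_r=\log\int e^{\sum_lz_l(\sigma)-(c_r)_{\sigma\sigma}}\dd\mu(\sigma),
 \qquad X_{l-1}=\zeta_l^{-1}\log\E_{z_l}e^{\zeta_lX_l};
 \label{eq:recursion}
\end{equation}
see \cite[Chapter~2]{Panchenko}. In particular,
$\bar F_N(0,\sfq;\mu_1^{\otimes N})=\bar F_1(0,\sfq;\mu_1)$.

\begin{lem}
\label{lem:hopf}
Let $g,g_0,g_1$ be admissible.
\begin{enumerate}
\item[(i)] Let $\cH:\cK\to\R$ be differentiable along segments, with
gradient $\nabla\cH(\sfp)\in\cQ_\infty$. Every maximizer $\sfp$ of $\cH-g^*$
on $\cK$ is a subgradient of $g$ at $\nabla\cH(\sfp)$.
\item[(ii)] We have
$\cS_tg_0(\sfq)-\cS_tg_1(\sfq)\leq\sup_{\sfp\in\cK}(g_0-g_1)(\sfq+t\nabla\xi(\sfp))$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $\tilde\sfp\in\cK$ be a subgradient of $g$ at
$\sfq'=\nabla\cH(\sfp)$. Move $\sfp$ towards $\tilde\sfp$. Maximality and the
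convexity of $g^*$ give
$\langle\sfp,\sfq'\rangle-g^*(\sfp)\geq
\langle\tilde\sfp,\sfq'\rangle-g^*(\tilde\sfp)=g(\sfq')$. The reverse
inequality holds by definition.

(ii) Call the right side $\eta$. Let
$\cH(\sfp)=\langle\sfp,\sfq\rangle+t\int\xi(\sfp)$ and, with $0\cdot\infty=0$,
\[
 \phi(\theta)=\max_{\sfp_0,\sfp_1\in\cK}
 \bigl\{\cH((1-\theta)\sfp_0+\theta\sfp_1)
 -(1-\theta)g_0^*(\sfp_0)-\theta g_1^*(\sfp_1)\bigr\}.
\]
The functions $g_i^*$ are lower semicontinuous and bounded below. So the
maximum is attained, and $\phi$ is upper semicontinuous on $[0,1]$. For
$\theta<1$, take a maximizer and let
$\sfq'=\nabla\cH((1-\theta)\sfp_0+\theta\sfp_1)$. By (i), each $\sfp_i$ is a
subgradient of $g_i$ at $\sfq'$; if $\theta=0$, we are free to choose
$\sfp_1$ in this way. Keeping $\sfp_0,\sfp_1$ fixed shows that the lower
right derivative of $\phi$ at $\theta$ is at least
$g_1(\sfq')-g_0(\sfq')\geq-\eta$. For $\eta'>\eta$, the largest element of
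the closed set $\{\theta:\phi(\theta)\geq\phi(0)-\eta'\theta\}$ must
therefore be $1$.
\end{proof}

The next lemma is a version of an estimate in \cite[Section~3.3]{Ho}.

\begin{lem}
\label{lem:pieces}
If $\mu=\mu_1+\cdots+\mu_J$ has finite support, then
\[
 0\leq\min_j\bar F_N(t,\sfq;\mu_j)-\bar F_N(t,\sfq;\mu)
 \leq C\Bigl(\sqrt{\frac{\log J}N}+\frac{\log J}N\Bigr).
\]
\end{lem}

\begin{proof}
Let $0<\eta<1$. At a cost $C\eta$, we may take $\sfq$ to be a step path with
$\zeta_1\geq\eta$. Let $X_l^j$ be given by \eqref{eq:recursion} for $\mu_j$.
The inequality $e^{\zeta X_l}\leq\sum_je^{\zeta X_l^j}$ holds for $l=r$ and
$\zeta=1$. It persists when $\zeta>0$ decreases, and for $\zeta=\zeta_l$ it
passes from $l$ to $l-1$ by integration. Hence
$e^{\eta X_0}\leq\sum_je^{\eta X_0^j}$. Each $X_0^j$ is $1$-Lipschitz in
$z_0$ for the supremum norm, and $\Var z_0(\sigma)\leq CN$. Jensen's
inequality and Gaussian concentration now yield
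$\E X_0\leq\max_j\E X_0^j+\eta^{-1}\log J+CN\eta$. Optimize over $\eta$.
\end{proof}

\subsection{Finite support}

Suppose that $P_1$ has $M$ atoms, and put
\[
 \epsilon_N=\log N\sqrt{\frac{M+\log N}N}.
\]
We shall prove that
\begin{equation}
 |\bar F_N(t,\sfq)-f(t,\sfq)|\leq C\epsilon_N.
 \label{eq:finite-rate}
\end{equation}
Both terms lie in $[0,C]$; for $f$, take $\sfp=0$ for the lower bound, and
$\nu=P_1$, $\sfq'=0$ for the upper bound. We may thus assume that
$\epsilon_N\leq1$, so that $M\leq3N$. Write $L(\sigma)$ for the empirical
measure of the columns of $\sigma\in(\supp P_1)^N$. We call its possible
values types, and set $\Sigma_N(L)=\{\sigma:L(\sigma)=L\}$. There are at most
$(N+1)^M$ types. The following is a quantitative equivalence of ensembles;
compare \cite{CHI}.

\begin{lem}
\label{lem:ensembles}
Every type $L$ satisfies $\bar F_N(0,\cdot\,;\Sigma_N(L))\geq\psi^L$. For
each $\nu\in\mathcal P$ there is a type $L$, independent of $\sfq$, such that
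$\|L-\nu\|_1\leq2M/N$ and
\begin{equation}
 \bar F_N(0,\sfq;\Sigma_N(L))\leq\psi^\nu(\sfq)+C\epsilon_N.
 \label{eq:ensembles}
\end{equation}
The function $\psi^\nu$ is admissible.
\end{lem}

\begin{proof}
Restricting $(e^hP_1)^{\otimes N}$ to $\Sigma_N(L)$ gives
\begin{equation}
 \bar F_1(0,\sfq;e^hP_1)+\int h\dd L\leq\bar F_N(0,\sfq;\Sigma_N(L)),
 \label{eq:easy-ensembles}
\end{equation}
which is the first claim. Let $\ell(x)=\log P_1(\{x\})$. To construct $L$,
round the masses of $\nu$ down to multiples of $1/N$, and give the remainder
to an atom maximizing $\ell$. Then $\|L-\nu\|_1\leq2M/N$ and
$\int\ell\dd L\geq\int\ell\dd\nu$. By continuity, it is enough to prove
\eqref{eq:ensembles} for step paths.

Let $\gamma(L')$ be the free energy at $(0,\sfq)$ of the counting measure on
$\Sigma_N(L')$, so that
$\bar F_N(0,\sfq;\Sigma_N(L))=\gamma(L)-\int\ell\dd L$. There is a map
$\Sigma_N(L')\to\Sigma_N(L)$ changing $n=N\|L-L'\|_1/2$ spins. Its fibers
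have at most $(NM)^n$ elements, and it changes the kernel
$\sfq\cdot\sigma\tau^\tp$ by at most $4nQ$. By \eqref{eq:comparison},
\begin{equation}
 \gamma(L)\leq\gamma(L')+\theta\|L-L'\|_1,\qquad\theta=2Q+\log(NM).
 \label{eq:type-lipschitz}
\end{equation}

Let $S=\supp\nu$, and for $v\in\R^S$ let $\mu_v=\sum_{x\in S}e^{v(x)}\delta_x$.
The function $v\mapsto\bar F_1(0,\sfq;\mu_v)+\int v\dd\nu$ is unchanged by
adding a constant to $v$, and is at most $Q-\max v+\int v\dd\nu$. It
therefore attains its maximum $\Lambda$ at some $v$. Taking $h=v-\ell$ on $S$
and $h\to-\infty$ elsewhere shows that
$\Lambda-\int\ell\dd\nu\leq\psi^\nu(\sfq)$.

Consider the Gibbs measure with reference $\mu_v^{\otimes N}$.
Differentiating \eqref{eq:recursion} in $\mu$ shows that the density of
$\sigma$ under $\E\langle\cdot\rangle$ is
\[
 \E\Bigl[e^{\sum_lz_l(\sigma)-(c_r)_{\sigma\sigma}-X_r}
 \prod_{l=1}^re^{\zeta_l(X_l-X_{l-1})}\Bigr].
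\]
This factorizes over the sites. So the spins are independent, and by the
optimality of $v$ each has law $\nu$. Hence $\E\langle L(\sigma)\rangle=\nu$
and $\E\langle\|L(\sigma)-\nu\|_1\rangle\leq\sqrt{M/N}$. For
$\mu'=\sum_{\sigma\in S^N}e^{-\theta N\|L(\sigma)-\nu\|_1}\delta_\sigma$,
Jensen's inequality gives
$\bar F_N(0,\sfq;\mu')\leq\Lambda+\theta\sqrt{M/N}$. On the other hand,
Lemma~\ref{lem:pieces} and \eqref{eq:type-lipschitz} give
\[
 \bar F_N(0,\sfq;\mu')
 \geq\min_{L'}\{\gamma(L')+\theta\|L'-\nu\|_1\}-C\epsilon_N
 \geq\gamma(L)-\theta\|L-\nu\|_1-C\epsilon_N.
\]
Thus $\gamma(L)\leq\Lambda+C\epsilon_N$, and \eqref{eq:ensembles} follows.

Finally, as $N\to\infty$, \eqref{eq:ensembles} and
\eqref{eq:easy-ensembles} show that $\psi^\nu$ is the pointwise limit of the
admissible functions $\bar F_N(0,\cdot\,;\Sigma_N(L))$.
\end{proof}

By Lemma~\ref{lem:pieces} and Proposition~\ref{prop:orbit},
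$\bar F_N(t,\sfq)$ is within $C\epsilon_N$ of
\[
 \min_L\cS_t\bigl[\bar F_N(0,\cdot\,;\Sigma_N(L))\bigr](\sfq).
\]
This minimum is at least $f(t,\sfq)$ by the first claim of
Lemma~\ref{lem:ensembles}. It is at most $f(t,\sfq)+C\epsilon_N$ by
Lemma~\ref{lem:hopf}(ii) and \eqref{eq:ensembles}, used with
$Q+T\sup_{|a|\leq1}|\nabla\xi(a)|$ in place of $Q$. This proves
\eqref{eq:finite-rate}.

\subsection{Proof of Theorem~\ref{thm:main} assuming
Proposition~\ref{prop:orbit}}

We first identify the limit. Let $\pi$ be a Borel map from the unit ball to a
finite subset of it, with $|\pi(x)-x|\leq\rho$. Tildes denote images of
measures under $\pi$, and objects built from $\tilde P_1$. By
\eqref{eq:comparison}, replacing $P_1$ by $\tilde P_1$ changes $\bar F_N$ by
at most $C\rho$. In view of \eqref{eq:finite-rate}, it suffices to show that
$|f-\tilde f|\leq C\rho$.

For $\nu\in\mathcal P$, testing with functions $h\circ\pi$ gives
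\[
 \tilde\psi^{\tilde\nu}(\sfq')\leq\psi^\nu(\sfq')+2\rho|\sfq'|_{L^1}.
\]
By dominated convergence, continuous $h$ suffice in the definition of
$\psi^\nu$. Testing with those gives
$\liminf_{\rho\to0}\tilde\psi^{\tilde\nu}\geq\psi^\nu$. So $\psi^\nu$ is a
pointwise limit of admissible functions. It is thus admissible, and in
particular convex. Lemma~\ref{lem:hopf}(ii) gives $\tilde f\leq f+C\rho$.

Conversely, given $\tilde\nu\ll\tilde P_1$, let $\nu$ have density
$(\dd\tilde\nu/\dd\tilde P_1)\circ\pi$ with respect to $P_1$. For bounded
$h$, define $\tilde h\circ\pi=\E_{P_1}[h\,|\,\pi]$. Then
$\int h\dd\nu=\int\tilde h\dd\tilde\nu$, while \eqref{eq:comparison} and
Jensen's inequality give
\[
 \bar F_1(0,\sfq';e^hP_1)
 \leq\bar F_1(0,\sfq';e^{\tilde h}\tilde P_1)+2\rho|\sfq'|_{L^1}.
\]
Hence $\psi^\nu(\sfq')\leq\tilde\psi^{\tilde\nu}(\sfq')+2\rho|\sfq'|_{L^1}$,
and $f\leq\tilde f+C\rho$. This proves that $\bar F_N\to f$ for bounded
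paths. All these functions are $1$-Lipschitz for the $L^1$ norm, so the
convergence extends to $\cQ_1$.

For the rate, we discretize by matching moments instead.

\begin{lem}
\label{lem:moments}
If two probability measures $P_1,P_1'$ on the unit ball have the same moments
up to degree $k$, then their free energies differ by at most $C2^{-k}$,
uniformly in $N$.
\end{lem}

\begin{proof}
We replace $P_1$ by $P_1'$ at one site at a time. Let $x$ be the spin at this
site, and let $\sigma^-$ be the configuration with $x$ replaced by $0$.
Conditionally on $\mathfrak R$, a covariance computation shows that
\[
 H_N^{t,\sfq}(\sigma,\alpha)-H_N^{t,\sfq}(\sigma^-,\alpha)
 =Z-\tfrac12\Var Z,
\]
where the centered Gaussian field $Z=Z(\sigma^-,x,\alpha)$ is independent of
the field $H_N^{t,\sfq}(\sigma^-,\alpha)$. For fixed $(\sigma^-,\alpha)$, its
covariance at $x,y$ is $\chi(xy^\tp)$, where, with
$R^-=R(\sigma^-,\sigma^-)$,
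\[
 \chi(a)=2tN\bigl(\xi(R^-+a/N)-\xi(R^-)\bigr)+2\sfq(1)\cdot a.
\]
Let $A=\int e^{Z-\frac12\Var Z}\dd P_1(x)$, and define $A'$ likewise. Then
\[
 \E(A-A')^2=\iint e^{\chi(xy^\tp)}\dd(P_1-P_1')(x)\dd(P_1-P_1')(y)
 \leq C4^{-k}.
\]
Indeed, $z\mapsto e^{\chi(zxy^\tp)}$ is entire and bounded by $C$ on
$\{|z|\leq4\}$, and its Taylor coefficients of order at most $k$ are
polynomials in $x$ of degree at most $k$.

The replacement changes $N\bar F_N$ by
$\E\log\langle A\rangle_--\E\log\langle A'\rangle_-$, where
$\langle\cdot\rangle_-$ is the Gibbs average for
$H_N^{t,\sfq}(\sigma^-,\alpha)$. By Jensen's inequality,
$\E\langle A\rangle_-^{-2}+\E\langle A'\rangle_-^{-2}\leq C$. Since
$|\log a-\log a'|\leq|a-a'|(1/a+1/a')$, the Cauchy--Schwarz inequality bounds
the change by $C2^{-k}$. Sum over the $N$ sites.
\end{proof}

Take $k=\lceil\log_2N\rceil$. By Carath\'eodory's theorem, we can choose
$P_1'$ with $M\leq\binom{k+D}D\leq C(\log N)^D$ atoms.
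Lemma~\ref{lem:moments} shows that the free energies of size $N$ for $P_1$
and $P_1'$ differ by at most $C/N$, and so do their limits. Applying
\eqref{eq:finite-rate} to $P_1'$ proves \eqref{eq:rate}.

\section{Convexity in the covariance}
\label{sec:convexity}

From now until Section~\ref{sec:example}, $\Sigma$ and $\mu$ are as in
Proposition~\ref{prop:orbit}. Let $\mathcal C$ be the cone of bounded
right-continuous increasing paths of positive semidefinite
$\Sigma\times\Sigma$ matrices that are invariant under permutations of the
sites.

\begin{prop}
\label{prop:convex}
The function $\cF$ is convex on $\mathcal C$.
\end{prop}

\subsection{Proof of Theorem~\ref{thm:concavity}}

By continuity, we may assume that $c$ is positive definite. By Pr\'ekopa's
theorem, $x=X_c+Y$ then has a density $e^{-W}$ with $W$ smooth and convex.
Set
\[
 \phi(x)=\log\sum_ie^{x_i},\qquad m=\nabla\phi,\qquad v_i=e_i-m,\qquad
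 V=\nabla^2\phi.
\]
We have $\nabla\log m_i=v_i$, $\sum_im_iv_i=0$ and
\begin{equation}
 V=\sum_im_iv_iv_i^\tp=\frac12\sum_{i,j}m_im_j(e_i-e_j)(e_i-e_j)^\tp.
 \label{eq:edges}
\end{equation}
Let $\kappa$ be symmetric and $G$-invariant. The second derivative of our
function in the direction $\kappa$ is
$\frac14\E(\kappa\cdot\nabla^2)^2\phi(x)$. The fourth derivatives of $\phi$
are cumulants, so
\[
 (\kappa\cdot\nabla^2)^2\phi
 =\Var_{i\sim m}(v_i^\tp\kappa v_i)-2\tr(\kappa V\kappa V).
\]
Put $F=\kappa m$. Then $v_i^\tp\kappa v_i=\kappa_{ii}-2F_i+m^\tp\kappa m$,
and $\kappa_{ii}$ does not depend on $i$. The variance is therefore
$4F^\tp VF$, and we have to show that
\begin{equation}
 \|F\|^2:=\E[F^\tp VF]\leq\tfrac12\E\tr(\kappa V\kappa V).
 \label{eq:poincare}
\end{equation}

We work in the Hilbert space of maps $\R^I\to\R^I/\R\mathbf1$ with this norm,
and denote its inner product by $(\cdot,\cdot)$. Note that $V$ is positive
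definite on $\R^I/\R\mathbf1$. Let $L_0=\Delta-\nabla W\cdot\nabla$. The
operator $L_{ij}=L_0+(v_i+v_j)\cdot\nabla$ is symmetric for the measure
$m_im_je^{-W}\dd x$, whose potential has Hessian $\nabla^2W+2V\succeq2V$.
Bochner's formula gives, for $w\in C_c^\infty(\R^I)$,
\begin{equation}
 \E[m_im_j(L_{ij}w)^2]\geq2\,\E[m_im_j\,\nabla w^\tp V\nabla w].
 \label{eq:bochner}
\end{equation}
For $U\in C_c^\infty(\R^I;\R^I)$, with Jacobian $J_{ik}=\partial_kU_i$,
define $(\cL U)_i=L_0U_i+v_i^\tp Jv_i$. This operator is well defined modulo
$\R\mathbf1$. Since $e_i-e_j=v_i-v_j$,
\begin{equation}
 L_{ij}(U_i-U_j)=(\cL U)_i-(\cL U)_j+v_i^\tp(J-J^\tp)v_j.
 \label{eq:hodge}
\end{equation}
For the weights $m_im_j$, the last term is orthogonal to every array of the
form $a_i-a_j$. Write $\tilde J=V^{1/2}JV^{1/2}$, apply \eqref{eq:bochner} to
$w=U_i-U_j$, and sum over $i,j$. By \eqref{eq:edges} and \eqref{eq:hodge}, we
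get $\|\cL U\|^2+\frac12\E|\tilde J-\tilde J^\tp|^2\geq2\E|\tilde J|^2$,
that is,
\begin{equation}
 \|\cL U\|^2\geq\tfrac12\E|\tilde J+\tilde J^\tp|^2.
 \label{eq:coercive}
\end{equation}
The same orthogonality and integration by parts give, for every smooth $F'$
with Jacobian $J'$,
\begin{equation}
 (F',\cL U)=\frac12\sum_{i,j}\E[m_im_j(F_i'-F_j')L_{ij}(U_i-U_j)]
 =-\E\tr(J'^\tp VJ).
 \label{eq:ibp}
\end{equation}
The Jacobian of $F$ is $\kappa V$. As $\tilde\kappa=V^{1/2}\kappa V^{1/2}$ is
symmetric, $(F,\cL U)=-\frac12\E[\tilde\kappa\cdot(\tilde J+\tilde J^\tp)]$.
With \eqref{eq:coercive}, this yields
\[
 (F,\cL U)^2\leq\tfrac12\E\tr(\kappa V\kappa V)\,\|\cL U\|^2.
\]

To obtain \eqref{eq:poincare}, it remains to show that $F$ lies in the
closure of $\cL(C_c^\infty)$. Let $F'$ be orthogonal to this space. The
operator $\cL$ has smooth coefficients and principal part $\Delta$, so $F'$
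is smooth by elliptic regularity. Taking $U=\chi^2F'$ in \eqref{eq:ibp}, for
a cutoff function $\chi$, gives
\[
 \E[\chi^2\tr(J'^\tp VJ')]\leq4\sup|\nabla\chi|^2\,\|F'\|^2.
\]
Letting $\chi\uparrow1$ with $\sup|\nabla\chi|\to0$, we see that $F'$ is
constant modulo $\R\mathbf1$. Now the vector $\E[VF]$ is $G$-invariant and
orthogonal to $\mathbf1$, so it vanishes by transitivity. Hence $(F,F')=0$,
which completes the proof.

\subsection{Proof of Proposition~\ref{prop:convex}}

By \eqref{eq:comparison}, it is enough to consider step paths with fixed jump
points $\zeta_1<\cdots<\zeta_r$. The term $c(1)_{\sigma\sigma}$ is linear in
$c$ and independent of $\sigma$. We must therefore prove the concavity of
\begin{equation}
 \E\log\frac{\sum_\alpha w_\alpha\sum_{\sigma\in\Sigma}e^{X(\sigma,\alpha)}}
 {\sum_\alpha w_\alpha},\qquad
 w_\alpha=\prod_{l=1}^r\Gamma_{\alpha|l}^{-1/\zeta_l},\quad\alpha\in\mathbb N^r.
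 \label{eq:discrete}
\end{equation}
Here, for each vertex $\beta$ of the tree, $(\Gamma_{\beta a})_{a\geq1}$ are
the arrival times of an independent unit Poisson process. The Gaussian field
$X$ has covariance $2(c_l)_{\sigma\sigma'}$ when $\alpha$ and $\alpha'$
branch at depth $l$.

For $a\leq n$, put $E_{\beta a}=\log(\Gamma_{\beta(n+1)}/\Gamma_{\beta a})$.
Replace $w_\alpha$ in \eqref{eq:discrete} by
\[
 w^n_\alpha=\mathbf1_{\{\alpha\in[n]^r\}}
 \prod_{l=1}^r(n^{-1}e^{E_{\alpha|l}})^{1/\zeta_l}.
\]
The tree $[n]^r$ has polynomially many vertices, so large deviations for
$\Gamma_{\beta(n+1)}/n$ give
$\max_{\alpha\in[n]^r}|w_\alpha^n/w_\alpha-1|\to0$ almost surely. The ratio
in \eqref{eq:discrete} thus converges almost surely. By Jensen's inequality,
the ratio and its inverse have bounded expectations, so the expected
logarithms converge as well.

After a uniform relabeling of the children of each vertex, the variables
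$E_{\beta a}$ are independent standard exponentials. The vector
$Y(\sigma,\alpha)=\sum_lE_{\alpha|l}/\zeta_l$ is then log-concave. The laws
of $X$ and $Y$ are invariant under site permutations and tree automorphisms,
which together act transitively on $\Sigma\times[n]^r$. The denominator does
not depend on $c$, so Theorem~\ref{thm:concavity} gives concavity for each
$n$, and hence in the limit.

\section{Reduction to a decoupling estimate}
\label{sec:interpolation}

\subsection{The Parisi equation}

Let $c\in\mathcal C$ be continuous and piecewise affine. We use
\cite[Lemmas~3.5 and~3.6]{Ho} for a single site whose spin is a basis vector
$e_\sigma$ of $\R^\Sigma$. These lemmas are stated for $C^1$ paths, and their
proofs apply piece by piece; see also \cite[Section~2]{BM}. They give the
following facts. The equation
\[
 \partial_s\Phi+\dot c(s)\cdot(\nabla^2\Phi+s\nabla\Phi\nabla\Phi^\tp)=0,
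 \qquad\Phi(1,x)=\log\int e^{x_\sigma-c(1)_{\sigma\sigma}}\dd\mu(\sigma)
\]
has a unique solution with bounded gradient. It is convex in $x$, with
bounded spatial derivatives of every positive order. For a standard Gaussian
vector $z$ and an independent Brownian motion $B$, let
\[
 X_0=\sqrt{2c(0)}\,z,\qquad
 \dd X_s=2s\dot c(s)\nabla\Phi(s,X_s)\dd s+\sqrt{2\dot c(s)}\dd B_s,
\]
and let $(\cG_s)$ be the filtration of $(z,B)$. Then $\cF(c)=-\E\Phi(0,X_0)$.
Put
\[
 m_s=\nabla\Phi(s,X_s),\qquad V_s=\diag(m_s)-m_sm_s^\tp,\qquad
 K_s=\nabla^2\Phi(s,X_s).
\]
If $\sigma$ is sampled from $m_1$, then $m_s$ is its conditional law given
$\cG_s$, and
\begin{equation}
 K_s=sV_s+\E\Bigl[\int_s^1V_r\dd r\,\Big|\,\cG_s\Bigr]\succeq sV_s,
 \qquad\dd m_s=K_s\sqrt{2\dot c(s)}\dd B_s.
 \label{eq:hessian}
\end{equation}
In particular, $\Pi(s)=\E[m_sm_s^\tp]$ satisfies
\begin{equation}
 \dot\Pi(s)=2\,\E[K_s\dot c(s)K_s].
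 \label{eq:pi-dot}
\end{equation}

\begin{lem}
\label{lem:derivative}
If $c+\kappa\in\mathcal C$ is also continuous and piecewise affine, the right
derivative of $\cF(c+\varepsilon\kappa)$ at $\varepsilon=0$ is
$\int_0^1\kappa(s)\cdot\Pi(s)\dd s$.
\end{lem}

\begin{proof}
The difference of the solutions for $c+\varepsilon\kappa$ and $c$ solves a
linear equation with bounded drift and source
$\varepsilon\dot\kappa\cdot(\nabla^2\Phi+s\nabla\Phi\nabla\Phi^\tp)$. It is
thus $O(\varepsilon)$ uniformly. The Hessians are uniformly bounded by
\eqref{eq:hessian}, so its gradient tends to $0$, and the coefficients of the
linear equation converge to those of $X$. With $S=\E[e_\sigma e_\sigma^\tp]$,
the Feynman--Kac formula shows that the derivative of $\E\Phi(0,X_0)$ is
\[
 \kappa(0)\cdot\E K_0+\int_0^1\dot\kappa(s)\cdot(\E K_s+s\Pi(s))\dd s
 -\kappa(1)\cdot S.
\]
Since $\E V_s=S-\Pi(s)$, \eqref{eq:hessian} gives
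$\E K_s+s\Pi(s)=S-\int_s^1\Pi$. Integrate by parts.
\end{proof}

\subsection{Tensor powers of the overlap}

We now give each tensor power of the overlap its own path. Let
$n=1+\lceil\log_2N\rceil$. For $k\leq n$, put
$A_k(\sigma)=(N^{-1/2}\sigma)^{\otimes k}$, so that $|A_k|\leq1$ and
$A_k(\sigma)A_k(\tau)^\tp=R(\sigma,\tau)^{\otimes k}$. The maps
\[
 \sR_k[b]=\sum_{\sigma,\tau\in\Sigma}b_{\sigma\tau}R(\sigma,\tau)^{\otimes k},
 \qquad\sR_k^*[a]_{\sigma\tau}=a\cdot R(\sigma,\tau)^{\otimes k}
\]
are adjoint and completely positive. Let $\mathbf Q$ be the cone of tuples
$\bq=(\sfq_1,\ldots,\sfq_n)$, where $\sfq_k$ is a bounded right-continuous
increasing path in $S_+^{D^k}$. Let $\mathbf K$ be the compact subset on
which all traces are at most $1$. Define
\[
 \sF(\bq)=N^{-1}\cF(c),\qquad c=N\sum_{k=1}^n\sR_k^*[\sfq_k].
\]
By Proposition~\ref{prop:convex} and \eqref{eq:comparison}, $\sF$ is convex
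and Lipschitz for the $L^1$ norm.

If $\bq$ is continuous and piecewise affine, then
$\bp^{\bq}=(\sR_k[\Pi])_{k\leq n}$ belongs to $\mathbf K$. Such paths are
dense, so Lemma~\ref{lem:derivative} shows that $\bp^{\bq}$ is a subgradient
of $\sF$ at $\bq$. By compactness, $\sF$ has a subgradient in $\mathbf K$ at
every point. In particular, $g=\sF(\cdot,0,\ldots,0)$ is admissible. We call
a continuous piecewise affine $\bq$ \emph{regular} if all $\sfq_k(0)$ and all
slopes $\dot\sfq_k$ are positive definite. A regular $\bq$ can be perturbed
in every piecewise affine direction, so $\bp^{\bq}$ is then the only
subgradient.

The next estimate says that $\sfp_{k+1}$ is close to $\sfp_1\otimes\sfp_k$ in
the direction $\sB$, provided that the slopes of $\bq$ dominate the
increments of $\bp$ in that direction. It does not depend on the smallest
eigenvalues of the slopes. This allows us to avoid the perturbation of size
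$N^{-1/4}$ used in \cite{Ho}.

\begin{prop}
\label{prop:decoupling}
Let $\bq$ be regular and affine on $I=[s_*,s_*+\delta]\subset(0,1]$. Put
$\bp=\bp^{\bq}$ and $\Delta_i=\sfp_i(s_*+\delta)-\sfp_i(s_*)$. Let
$1\leq k<n$, $\sB\in S_+^{D^{k+1}}$ and $\lambda>0$, and suppose that on $I$,
\begin{equation}
 \dot\sfq_1\succeq\frac\lambda{2\delta}\cT_{\sB}(\Delta_k),\qquad
 \dot\sfq_k\succeq\frac\lambda{2\delta}\cT_{\sB}^*(\Delta_1).
 \label{eq:slopes}
\end{equation}
Then
\[
 \frac1\delta\int_I|\sB\cdot(\sfp_{k+1}-\sfp_1\otimes\sfp_k)|\dd s
 \leq\frac{2D\sqrt{|\sB|}}{s_*\sqrt{N\lambda}}
 +\frac{4D^2}{s_*\delta N\lambda}+6|\sB|(\tr\Delta_1+\tr\Delta_k).
\]
\end{prop}

\subsection{Proof of Proposition~\ref{prop:orbit} assuming
Proposition~\ref{prop:decoupling}}

Let $\sF^*$ be the conjugate of $\sF$ on $\mathbf Q$. For continuous $\cH$,
write $\mathcal M(\cH)=\max_{\mathbf K}(\cH-\sF^*)$. For a tuple of matrices
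$a=(a_1,\ldots,a_n)$ and $1\leq k\leq n$, set
\begin{align*}
 \xi_k(a)&=t\sum_{d\leq k}\sC_d\cdot a_d
 +t\sum_{k<d\leq n}\sC_d\cdot\bigl(a_1^{\otimes(d-k)}\otimes a_k\bigr),\\
 \cH_k(\bp)&=\langle\sfp_1,\sfq\rangle+\int_0^1\xi_k(\bp(s))\dd s.
\end{align*}
Since $\cH_n$ is linear,
$\mathcal M(\cH_n)=\sF(\sfq+t\sC_1,t\sC_2,\ldots,t\sC_n)$. At the other end,
$\cH_1$ depends only on $\sfp_1$. We have $\sF^*(\bp)\geq g^*(\sfp_1)$.
Equality holds if $\sfp_2=\cdots=\sfp_n=0$, because subgradients are positive
semidefinite and hence $\sF(\bq)\geq g(\sfq_1)$. By \eqref{eq:tensor} and
\eqref{eq:comparison}, degrees above $n$ contribute $O(1/N)$. Thus
\begin{equation}
 |\mathcal M(\cH_n)-\bar F_N(t,\sfq;\mu)|
 +|\mathcal M(\cH_1)-\cS_tg(\sfq)|\leq C/N.
 \label{eq:endpoints}
\end{equation}

For $k<n$, we interpolate with
$\xi_{k,\lambda}=(1-\lambda)\xi_{k+1}+\lambda\xi_k$. Define $\sB_k(a_1)$ by
\[
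 \sB_k(a_1)\cdot y=t\sum_{k<d\leq n}\sC_d\cdot
 \bigl(a_1^{\otimes(d-k-1)}\otimes y\bigr).
\]
On $S^D_+$, this matrix is positive semidefinite and increasing, and
$|\sB_k(a_1)|\leq C4^{-k}$ if $|a_1|\leq1$. We have
\[
 \partial_\lambda\xi_{k,\lambda}(a)=-\sB_k(a_1)\cdot(a_{k+1}-a_1\otimes a_k).
\]
By Section~\ref{sec:prelim}, each partial gradient $\nabla_i\xi_{k,\lambda}$
is a sum of positive semidefinite increasing terms. Keep only the terms
obtained by differentiating one of the last two factors in
$\lambda\sB_k(a_1)\cdot(a_1\otimes a_k)$. For $0\preceq a\preceq a'$
componentwise and $\sB=\sB_k(a_1)$, this gives
\begin{equation}
\begin{aligned}
 \nabla_1\xi_{k,\lambda}(a')-\nabla_1\xi_{k,\lambda}(a)
 &\succeq\lambda\cT_{\sB}(a_k'-a_k),\\
 \nabla_k\xi_{k,\lambda}(a')-\nabla_k\xi_{k,\lambda}(a)
 &\succeq\lambda\cT_{\sB}^*(a_1'-a_1).
\end{aligned}
\label{eq:gradient-increments}
\end{equation}

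Next we discretize. Let $J=3+\lfloor\sqrt N(\log N)^{-3/2}\rfloor$,
$\delta=1/J$ and $s_j=j\delta$. For $0\leq j\leq J$, put
\[
 \varphi_j(s)=(1-|Js-j|)_+,\qquad w_j=\int_0^1\varphi_j,\qquad
 \bp^j=\frac1{w_j}\int_0^1\varphi_j\bp.
\]
Let $U_j$ have density $\varphi_j/w_j$ on $[0,1]$. The function
$\mathbb P(U_{j+1}\geq s)-\mathbb P(U_j\geq s)$ is nonnegative. For
$1\leq j\leq J-2$ and $s=s_j+x\delta$ with $0\leq x\leq1$, it equals
$1-x^2/2-(1-x)^2/2\geq1/2$. Integrating against $\dd\bp(s)$ shows that
$\bp^j$ is increasing in $j$, and that
\begin{equation}
 \bp^{j+1}-\bp^j\succeq\tfrac12\bigl(\bp(s_{j+1})-\bp(s_j)\bigr),
 \qquad1\leq j\leq J-2.
 \label{eq:hat}
\end{equation}
Monotonicity also gives, for $\bp\in\mathbf K$ and each $i$,
\begin{equation}
 \sum_j\ \sup_{|s-s_j|\leq\delta}|\sfp_i(s)-\sfp_i^j|\leq2.
 \label{eq:oscillation}
\end{equation}
Define
\[
 \cH_{k,\lambda}(\bp)=\sum_{j=0}^Jw_j\bigl(\sfq^j\cdot\sfp_1^j
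 +\xi_{k,\lambda}(\bp^j)\bigr)
 +\frac1{nN}\sum_{i=1}^n\int_0^1(1+s)\tr\sfp_i(s)\dd s.
\]
The Lipschitz constants of $\xi_k$ in its $n$ arguments, on the unit balls,
sum to at most $t\sum_dd|\sC_d|$. So by \eqref{eq:oscillation},
\begin{equation}
 \sup_{\mathbf K}|\cH_{1,1}-\cH_1|+\sup_{\mathbf K}|\cH_{n-1,0}-\cH_n|
 \leq C(\delta+1/N).
 \label{eq:discretization}
\end{equation}
Also $\cH_{k,0}=\cH_{k+1,1}$. It remains to bound the increments of the
Lipschitz functions $\phi_k(\lambda)=\mathcal M(\cH_{k,\lambda})$.

Let $\lambda>0$ be a point of differentiability of $\phi_k$, and let $\bp$ be
a maximizer. By the envelope theorem,
\begin{equation}
 \phi_k'(\lambda)=-\sum_jw_j\sB_k(\sfp_1^j)\cdot
 (\sfp_{k+1}^j-\sfp_1^j\otimes\sfp_k^j).
 \label{eq:envelope}
\end{equation}
The gradient $\bq=\nabla\cH_{k,\lambda}(\bp)$ has components
\[
 \sfq_i(s)=\sum_j\varphi_j(s)\bigl(\mathbf1_{\{i=1\}}\sfq^j
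 +\nabla_i\xi_{k,\lambda}(\bp^j)\bigr)+\frac{1+s}{nN}\,\mathrm{Id},
\]
so it is regular. By the argument of Lemma~\ref{lem:hopf}(i), $\bp$ is a
subgradient of $\sF$ at $\bq$. Hence $\bp=\bp^{\bq}$. By
\eqref{eq:gradient-increments} and \eqref{eq:hat}, condition
\eqref{eq:slopes} holds on $[s_j,s_{j+1}]$ with $\sB=\sB_k(\sfp_1^j)$, for
$1\leq j\leq J-2$.

In \eqref{eq:envelope}, discard the three other values of $j$. In the
remaining terms, replace the last factor by the average of
$\sfp_{k+1}-\sfp_1\otimes\sfp_k$ over $[s_j,s_{j+1}]$. By
\eqref{eq:oscillation}, the total cost is at most $C4^{-k}\delta$. Now apply
Proposition~\ref{prop:decoupling} and use
$\sum_{j\geq1}\delta/s_j\leq C\log N$. We obtain
\[
 |\phi_k'(\lambda)|\leq C\Bigl(\frac{2^{-k}\log N}{\sqrt{N\lambda}}
 +\frac{J\log N}{N\lambda}+\frac{4^{-k}}J\Bigr).
\]
For $\lambda\leq1/N$, we use $|\phi_k'|\leq C4^{-k}$ instead. Integration in
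$\lambda$ and summation in $k$ give
\[
 \sum_{k<n}|\phi_k(1)-\phi_k(0)|
 \leq C\Bigl(\frac{\log N}{\sqrt N}+\frac{J(\log N)^3}N+\frac1J\Bigr)
 \leq C\frac{(\log N)^{3/2}}{\sqrt N}.
\]
Together with \eqref{eq:endpoints} and \eqref{eq:discretization}, this proves
Proposition~\ref{prop:orbit}.

\section{Proof of Proposition~\ref{prop:decoupling}}
\label{sec:decoupling}

Set $\sM_i(s)=\E[A_i(\sigma)\,|\,\cG_s]$ and
$Y_i(s)=\sM_i(s)\sM_i(s)^\tp$, so that $\sfp_i(s)=\E Y_i(s)$. For a
$D^i\times D^i$ matrix $a$, write $\hat a=\sR_i^*[a]$ and
\[
 \cA_i(a)=\int_I\E\,\sR_i[K_s\hat aK_s]\dd s,\qquad\text{so that}\qquad
 a\cdot\cA_i(a)=\int_I\E|K_s^{1/2}\hat aK_s^{1/2}|^2\dd s.
\]
The map $\cA_i$ is completely positive. It is also self-adjoint and
nonnegative for the Frobenius inner product. We need two lemmas.

\begin{lem}
\label{lem:bilinear}
Suppose that random matrices $x,y$ satisfy
$\E(a\cdot x)^2\leq\theta\,a\cdot\cA_1(a)$ and
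$\E(a'\cdot y)^2\leq\theta\,a'\cdot\cA_k(a')$ for all $a,a'$. Then
$|\E\,\sB\cdot(x\otimes y)|\leq D^2\theta\delta/(N\lambda)$.
\end{lem}

\begin{lem}
\label{lem:variance}
The matrix
\[
 U_i=\frac1\delta\int_I\bigl(A_i(\sigma)\sM_i(r)^\tp
 +\sM_i(r)A_i(\sigma)^\tp-Y_i(r)\bigr)\dd r
\]
satisfies $\Var(a\cdot U_i)\leq4(s_*\delta^2)^{-1}a\cdot\cA_i(a)$ for all $a$.
\end{lem}

We first compare $\sfp_{k+1}$ with $\E[Y_1\otimes Y_k]$. Since
$A_{k+1}=A_1\otimes A_k$, we have $\sM_{k+1}=\sM_1\otimes\sM_k+\Gamma$, where
\[
 \Gamma(s)=\E\bigl[(A_1(\sigma)-\sM_1(s))\otimes(A_k(\sigma)-\sM_k(s))
 \,\big|\,\cG_s\bigr].
\]
Consequently,
\[
 |\sB\cdot(Y_{k+1}-Y_1\otimes Y_k)|
 =\bigl||\sB^{1/2}\sM_{k+1}|^2-|\sB^{1/2}(\sM_1\otimes\sM_k)|^2\bigr|
 \leq2\sqrt{|\sB|}\,|\sB^{1/2}\Gamma|.
\]
Let $\sigma^1,\sigma^2$ be conditionally independent with law $m_s$, and put
\[
 x_i=(A_i(\sigma^1)-\sM_i(s))(A_i(\sigma^2)-\sM_i(s))^\tp.
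\]
Then $|\sB^{1/2}\Gamma(s)|^2=\E[\sB\cdot(x_1\otimes x_k)\,|\,\cG_s]$.
Moreover, $a\cdot x_i=(e_{\sigma^1}-m_s)^\tp\hat a(e_{\sigma^2}-m_s)$, so
\eqref{eq:hessian} gives
\[
 \E[(a\cdot x_i)^2\,|\,\cG_s]=\tr(\hat aV_s\hat a^\tp V_s)
 \leq s_*^{-2}|K_s^{1/2}\hat aK_s^{1/2}|^2.
\]
Take $s$ uniform on $I$ and apply Lemma~\ref{lem:bilinear} with
$\theta=(s_*^2\delta)^{-1}$. By the Cauchy--Schwarz inequality,
\begin{equation}
 \frac1\delta\int_I|\sB\cdot(\sfp_{k+1}-\E[Y_1\otimes Y_k])|\dd s
 \leq\frac{2D\sqrt{|\sB|}}{s_*\sqrt{N\lambda}}.
 \label{eq:thermal}
\end{equation}

We next bound the covariance of $Y_1(s)$ and $Y_k(s)$ for fixed $s\in I$. Let
$\hat Y_i=\E[U_i\,|\,\cG_s]$ and $Z_r=\sM_i(r)-\sM_i(s)$. The conditional
expectation of the integrand in $U_i$ is $Y_i(s)-Z_rZ_r^\tp$ for $r\leq s$,
and $Y_i(s)+\E[Z_rZ_r^\tp\,|\,\cG_s]$ for $r>s$. Since $\sM_i$ is a
martingale, $\E|Z_r|^2\leq\tr\Delta_i$. Hence
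\[
 \E|\hat Y_i-Y_i(s)|\leq\tr\Delta_i,\qquad|Y_i(s)|\leq1,\qquad|\hat Y_i|\leq3.
\]
Replacing $Y_1(s),Y_k(s)$ by $\hat Y_1,\hat Y_k$ thus changes their
covariance tensor by at most $6(\tr\Delta_1+\tr\Delta_k)$ in norm. By
Lemma~\ref{lem:variance}, we can apply Lemma~\ref{lem:bilinear} to the
matrices $\hat Y_i-\E\hat Y_i$ with $\theta=4(s_*\delta^2)^{-1}$. Therefore
\[
 |\sB\cdot(\E[Y_1\otimes Y_k]-\sfp_1\otimes\sfp_k)(s)|
 \leq\frac{4D^2}{s_*\delta N\lambda}+6|\sB|(\tr\Delta_1+\tr\Delta_k).
\]
Adding \eqref{eq:thermal} proves the proposition.

\subsection{Proof of Lemma~\ref{lem:bilinear}}

Since $\dot c\succeq N\sR_i^*[\dot\sfq_i]$, \eqref{eq:pi-dot} gives
$\Delta_i\succeq2N\cA_i(\dot\sfq_i)$. Put $\varrho=\delta/(N\lambda)$. By
\eqref{eq:slopes},
\[
 \cT_{\sB}^*\cA_1(\dot\sfq_1)\preceq\varrho\,\dot\sfq_k,\qquad
 \cT_{\sB}\cA_k(\dot\sfq_k)\preceq\varrho\,\dot\sfq_1.
\]
The completely positive map $\Psi=\cT_{\sB}\cA_k\cT_{\sB}^*\cA_1$ therefore
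satisfies $\Psi(\dot\sfq_1)\preceq\varrho^2\dot\sfq_1$. It preserves the
order on Hermitian matrices. These span all complex matrices, and each lies
between two multiples of $\dot\sfq_1\succ0$. Hence $\Psi^j=O(\varrho^{2j})$
as $j\to\infty$, and the spectral radius of $\Psi$ is at most $\varrho^2$.
With $\mathcal Z=\cA_1^{1/2}\cT_{\sB}\cA_k^{1/2}$, the maps $\Psi$ and
$\mathcal Z\mathcal Z^*$ have the same spectrum. So $\mathcal Z$ has operator
norm at most $\varrho$, and its rank is at most $D^2$.

By assumption, $x=\cA_1^{1/2}x'$ and $y=\cA_k^{1/2}y'$, where $x'$ and $y'$
have second moments at most $\theta$ in every unit direction. As
$\sB\cdot(x\otimes y)=x'\cdot\mathcal Zy'$, the singular value decomposition
of $\mathcal Z$ gives the bound $D^2\varrho\theta$.

\subsection{Proof of Lemma~\ref{lem:variance}}

We follow \cite{AL} and \cite[Section~4.2]{Ho}. We have
\[
 a\cdot U_i=\frac1\delta\int_I\bigl(e_\sigma^\tp\hat am_r
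 +m_r^\tp\hat ae_\sigma-m_r^\tp\hat am_r\bigr)\dd r.
\]
The matrix $\hat a$ and the law of $(X,\sigma)$ are invariant under site
permutations, which act transitively on $\Sigma$. So
$\E[a\cdot U_i\,|\,\sigma]$ is constant, and it suffices to bound the
variance given $\sigma=\tau$.

Consider the Gaussian law under which
$X_r=\sqrt{2c(0)}z+\int_0^r\sqrt{2\dot c}\dd B$. By It\^o's formula,
$\exp(\Phi(1,X_1)-\int_0^1\Phi(r,X_r)\dd r)$ is the Girsanov density that
produces the drift $2r\dot c\nabla\Phi$. The law of $X$ given $\sigma=\tau$
is thus obtained by tilting this Gaussian law with a density proportional to
\[
 \exp\Bigl(X_1\cdot e_\tau-\int_0^1\Phi(r,X_r)\dd r\Bigr).
\]
Expand $(z,B)$ in independent standard Gaussian coordinates. Condition on all
but the first $\ell$ of them, and call these $\zeta\in\R^\ell$. Then $X_r$ is
affine in $\zeta$, with some linear part $E_r$. The conditional law of
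$\zeta$ has a potential with Hessian
$H=\mathrm{Id}+\int_0^1E_r^\tp K_rE_r\dd r$. With
$y_r=(\hat a+\hat a^\tp)(e_\tau-m_r)$, the gradient of $a\cdot U_i$ in
$\zeta$ is $b=\delta^{-1}\int_IE_r^\tp K_ry_r\dd r$. For every
$w\in\R^\ell$, the Cauchy--Schwarz inequality gives
\[
 (w\cdot b)^2\leq\frac{w^\tp Hw}{\delta^2}\int_Iy_r^\tp K_ry_r\dd r,
 \qquad\text{so}\qquad
 b^\tp H^{-1}b\leq\frac1{\delta^2}\int_Iy_r^\tp K_ry_r\dd r.
\]
The Brascamp--Lieb inequality \cite[Theorem~4.1]{BL} bounds the conditional
variance by the conditional mean of $b^\tp H^{-1}b$. The tilted law is
equivalent to the Gaussian one, so the tail $\sigma$-field of the coordinates
is trivial. Letting $\ell\to\infty$ therefore removes the conditioning on the
coordinates, by backward martingale convergence. Averaging over $\tau$ and
conditioning on $\cG_r$, we find
\[
 \Var(a\cdot U_i)\leq\frac1{\delta^2}\int_I
 \E\tr\bigl(K_r(\hat a+\hat a^\tp)V_r(\hat a+\hat a^\tp)\bigr)\dd r.
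\]
Since $V_r\preceq K_r/s_*$, the trace is at most
$4s_*^{-1}|K_r^{1/2}\hat aK_r^{1/2}|^2$. This proves the lemma.

\section{Proof of Theorem~\ref{thm:example}}
\label{sec:example}

In this section, $C$ is a numerical constant. We call $i$ the label of the
spin $(e_i\pm e_3)/\sqrt2$. The last term of $\xi$ penalizes mixtures of the
two labels through the self-overlap, where $z=1$. When almost all labels
agree, the signs are nearly free, and two replicas have $z$ close to $0$.
At the boundary between the two pure phases, equation \eqref{eq:hj} therefore
does not detect this penalty.

\subsection{The free energy for large \texorpdfstring{$t$}{t}}

Let $\Sigma^\rho$ be the set of configurations with $\rho N$ labels equal to
$2$. By symmetry, we may take $\rho\leq1/2$. Put $\omega=\rho(1-\rho)$, and
let $\mathrm h$ be the binary entropy. On $\Sigma^\rho$, the self-overlap has
$(x,y,z)=(1-\rho,\rho,1)$, so
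\[
 \xi(R(\sigma,\sigma))=1+\omega-8\omega^2+32\omega^3
 \geq1+\frac\omega2\geq1+\frac\rho4.
\]
Write $H_N=H'+H''$, where $H''$ corresponds to the term $32x^3y^3z$. The
process $H'$ depends only on the labels. On $\Sigma^\rho$, it is indexed by
at most $e^{N\mathrm h(\rho)}$ label configurations, and its increments have
variance at most $CN\rho$. The process $H''$ is indexed by at most $4^N$
configurations and has variance at most $32N\rho^3$. The Gaussian maximal
inequality gives
\[
 \frac1N\E\max_{\Sigma^\rho}H_N
 \leq C\sqrt{\rho\,\mathrm h(\rho)}+C\rho^{3/2}
 \leq C\sqrt{\rho\,\mathrm h(\rho)}.
\]
Since $P_N(\Sigma^\rho)\leq2^{-N}e^{N\mathrm h(\rho)}$, Young's inequality
yields
\begin{equation}
 \bar F_N(t,0;\Sigma^\rho)\geq t+\log2+\frac{t\rho}8-C\mathrm h(\rho).
 \label{eq:barrier}
\end{equation}
Apply Lemma~\ref{lem:pieces} and let $N\to\infty$. The infimum over $\rho$ of
$t\rho/8-C\mathrm h(\rho)$ tends to $0$ as $t\to\infty$, so
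\begin{equation}
 \liminf_{t\to\infty}\bigl(f(t,0)-t-\log2\bigr)\geq0.
 \label{eq:f-lower}
\end{equation}

Let $\mu_i$ be uniform on the two spins with label $i$. If all labels equal
$i$, then $\xi(R(\sigma,\tau))=1$ for all $\sigma,\tau$, and $H_N$ does not
depend on the configuration. Restricting to this set gives
$f(t,\sfq)\leq t+\log2+\bar F_1(0,\sfq;\mu_i)$. The function
$\theta\mapsto\bar F_1(0,\theta\sfq;\mu_i)$ vanishes at $0$ and has
derivative $\frac12\int_0^1\sfq_{ii}$ there. Put
$\kappa_{ab}=\sfq(\alpha^a\wedge\alpha^b)\cdot\sigma^a(\sigma^b)^\tp$. By
Gaussian integration by parts, its second derivative is
\[
 2\E\langle\kappa_{12}(\kappa_{12}-4\kappa_{23}+3\kappa_{34})\rangle
 \leq16|\sfq|_{L^2}^2.
\]
Averaging over $i\in\{1,2\}$, we obtain, for all $t\geq0$ and $\sfq\in\cQ_2$,
\begin{equation}
 f(t,\sfq)\leq t+\log2+\langle\bar\sfp,\sfq\rangle+8|\sfq|_{L^2}^2,
 \qquad\bar\sfp=\diag(\tfrac14,\tfrac14,0).
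 \label{eq:f-upper}
\end{equation}
Note that $\xi(\bar\sfp)=3/4$.

\subsection{Proof of (i)}

We use two known properties of $u$. The first is Mourrat's bound
$u\leq\liminf_N\bar F_N$ on $\R_+\times\cQ_2$; see \cite{M23} and the
discussion following \cite[Theorem~1.1]{CM}. The second is the subsolution
property \cite[Section~4]{ChenXia}. Namely, $u$ is Lipschitz, and there is a
continuous function $\mathsf H$ on $L^2$, equal to $\int_0^1\xi(\sfp)$ on
$\cK$, such that
\begin{equation}
 \partial_t\phi\leq\mathsf H(\partial_{\sfq}\phi)
 \label{eq:subsolution}
\end{equation}
at every local maximum of $u-\phi$ on $(0,\infty)\times\cQ_2$, for every
smooth $\phi$. It is also shown there that this solution is the limit of the
finite-dimensional approximations used to define it in \cite{M23,CHI}.

Suppose that $u(t_0,0)\geq t_0+\log2-\varepsilon$ for some $t_0\geq2$ and
$0<\varepsilon<1/3$. Set
\[
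 \phi(t,\sfq)=t+\log2+\langle\bar\sfp,\sfq\rangle+9|\sfq|_{L^2}^2+(t-t_0)^2,
 \qquad d^2=|\sfq|_{L^2}^2+(t-t_0)^2.
\]
By Mourrat's bound and \eqref{eq:f-upper}, $u-\phi\leq-d^2$, while
$(u-\phi)(t_0,0)\geq-\varepsilon$. Stegall's principle \cite{Stegall} says
that a bounded continuous function on a closed bounded convex subset of a
Hilbert space attains its maximum after an arbitrarily small linear
perturbation. So there is a linear form $\ell$ of norm at most $\varepsilon$
such that $u-\phi-\ell(t-t_0,\sfq)$ attains its maximum on
$\{d\leq1\}\subset(0,\infty)\times\cQ_2$. At the maximizer,
$d^2\leq2\varepsilon<1$, so it is a local maximum. There, the gradient of the
test function is within $C\sqrt\varepsilon$ of $(1,\bar\sfp)$. Since
$\mathsf H(\bar\sfp)=3/4$, this contradicts \eqref{eq:subsolution} if
$\varepsilon=\varepsilon_0$ is small enough, independently of $t_0$.

Hence $u(t,0)<t+\log2-\varepsilon_0$ for all $t\geq2$. With
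\eqref{eq:f-lower}, this proves (i).

\subsection{Proof of (ii)}

For $|r|\leq1/2$, let $\sfq^r$ be the constant path $2\diag(1-r,1+r,0)$. Its
norm is at most $4$. With or without a restriction, the derivative of the
free energy in $r$ is $2\E\langle R_{22}-R_{11}\rangle$, where $R$ is the
overlap matrix of two replicas. For two configurations in $\Sigma^\rho$, we
have $2(R_{22}-R_{11})=2\rho-1$. Thus
\[
 \bar F_N(t,\sfq^r;\Sigma^\rho)=\bar F_N(t,\sfq^0;\Sigma^\rho)-r(1-2\rho).
\]
Passing from the zero path to $\sfq^0$ changes each restricted free energy by
at most $4$, and $\bar F_N(t,0;\Sigma^0)=t+\log2$. So by \eqref{eq:barrier}
and symmetry, for large $t$ the minimum of $\bar F_N(t,\sfq^0;\Sigma^\rho)$
is attained at some $\rho\leq1/4$, for every $N$. Lemma~\ref{lem:pieces} then
gives
\begin{equation}
 f(t,\sfq^r)\leq f(t,\sfq^0)-r/2,\qquad0\leq r\leq1/2.
 \label{eq:kink}
\end{equation}

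The unrestricted Gibbs measure depends on $r$ only through $2N$ independent
fields, one for each site and label. They are Gaussian with means
$-(1\mp r)$ and variances $2(1\mp r)$. Their joint law has relative entropy
at most $CNr^2$ with respect to the law at $r=0$. The derivative
$\partial_r\bar F_N(t,\sfq^r)$ is the expectation of a fixed function of
these fields, bounded by $1$, and it vanishes at $r=0$ by symmetry. By
Pinsker's inequality, there is a numerical constant $C_0\geq1$ such that
\[
 \bar F_N(t,\sfq^r)\geq\bar F_N(t,\sfq^0)-C_0\sqrt N\,r^2.
\]
Take $r=(4C_0\sqrt N)^{-1}$ and subtract \eqref{eq:kink}. This gives
\[
 (\bar F_N-f)(t,\sfq^r)-(\bar F_N-f)(t,\sfq^0)\geq\frac1{16C_0\sqrt N},
\]
which proves (ii).

\begin{thebibliography}{99}

\bibitem{Ho}
F.-H. Ho, \emph{Convergence of the free energy of vector spin glasses with
non-convex interactions}, arXiv:2609.39307 (2026).

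\bibitem{CM}
H.-B. Chen and J.-C. Mourrat, \emph{On the free energy of vector spin glasses
with nonconvex interactions}, Probab. Math. Phys. \textbf{6} (2025).

\bibitem{M21}
J.-C. Mourrat, \emph{Nonconvex interactions in mean-field spin glasses},
Probab. Math. Phys. \textbf{2} (2021), 281--339.

\bibitem{M23}
J.-C. Mourrat, \emph{Free energy upper bound for mean-field vector spin
glasses}, Ann. Inst. Henri Poincar\'e Probab. Stat. \textbf{59} (2023).

\bibitem{CHI}
H.-B. Chen, F.-H. Ho and V. Issa, \emph{A formula for the free energy of
non-convex vector spin glasses}, arXiv:2610.18744 (2026).

\bibitem{CIM}
H.-B. Chen, V. Issa and J.-C. Mourrat, \emph{Free energy of non-convex
multi-species spin glasses with centered Ising spins}, arXiv:2606.16636
(2026).

\bibitem{HoConcavity}
F.-H. Ho, \emph{A concavity theorem for the Parisi PDE}, arXiv:2606.15432
(2026).

\bibitem{BM}
J. Boursier and J.-C. Mourrat, \emph{Free energy of non-convex multi-species
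Ising spin glasses with external fields}, arXiv:2610.18350 (2026).

\bibitem{CMspherical}
H.-B. Chen and J.-C. Mourrat, \emph{Free energy of non-convex multi-species
spherical spin glasses}, arXiv:2609.32710 (2026).

\bibitem{Chen}
H.-B. Chen, \emph{Free energy of spherical vector spin glasses},
arXiv:2611.00710 (2026).

\bibitem{CMperceptron}
H.-B. Chen and J.-C. Mourrat, \emph{On Hamilton--Jacobi equations and
perceptron models}, arXiv:2611.20870 (2026).

\bibitem{AL}
P. M. Aronow and P. Lopatto, \emph{Quantitative Parisi formulas and
fluctuations in the Sherrington--Kirkpatrick model}, arXiv:2609.09103 (2026).

\bibitem{BarbierMacris}
J. Barbier and N. Macris, \emph{The adaptive interpolation method: a simple
scheme to prove replica formulas in Bayesian inference}, Probab. Theory
Related Fields \textbf{174} (2019).

\bibitem{CFM}
D. Cordero-Erausquin, M. Fradelizi and B. Maurey, \emph{The (B) conjecture
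for the Gaussian measure of dilates of symmetric convex sets and related
problems}, J. Funct. Anal. \textbf{214} (2004), 410--427.

\bibitem{MX}
E. Milman and B. Xu, \emph{Standard bubbles (and other M\"obius-flat
partitions) on model spaces are stable}, preprint (2025).

\bibitem{Panchenko}
D. Panchenko, \emph{The Sherrington--Kirkpatrick Model}, Springer, 2013.

\bibitem{BL}
H. J. Brascamp and E. H. Lieb, \emph{On extensions of the Brunn--Minkowski
and Pr\'ekopa--Leindler theorems, including inequalities for log concave
functions, and with an application to the diffusion equation}, J. Funct.
Anal. \textbf{22} (1976), 366--389.

\bibitem{ChenXia}
H.-B. Chen and J. Xia, \emph{Hamilton--Jacobi equations from mean-field spin
glasses}, Probab. Theory Related Fields (2025).

\bibitem{Stegall}
C. Stegall, \emph{Optimization of functions on certain subsets of Banach
spaces}, Math. Ann. \textbf{236} (1978), 171--176.

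\end{thebibliography}

\end{document}
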